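\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}^c}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\n}{\mathbf{n}}
\newcommand{\tw}{\widetilde w}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\Area}{\operatorname{Area}}

\title[Infinitely many $G$-invariant CMC hypersurfaces]{Infinitely many embedded $G$-invariant constant mean curvature hypersurfaces}
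\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let a compact Lie group $G$ act isometrically on a closed manifold $M^{n+1}$ with cohomogeneity at least $4$. Nothing is assumed about the non-principal orbits. We prove that, for every fixed $c>0$, each $G$-nondegenerate invariant minimal hypersurface is the multiplicity two limit of smooth embedded $G$-invariant hypersurfaces of constant mean curvature $c$, with catenoidal necks along orbits. Hence there are infinitely many such hypersurfaces for every $c>0$ in two situations: for a generic invariant metric, if all orbits have codimension at most $7$; and in all dimensions, for every invariant metric having a reflection that commutes with $G$.
\end{abstract}
\maketitle

\section{Introduction}

In a closed connected Riemannian manifold $M^{n+1}$, the boundaries of constant mean curvature (CMC) $c$ are the critical points of
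\[
\Ac(\Om)=\mH^n(\partial\Om)-c\,\mH^{n+1}(\Om).
\]
For $3\le n+1\le7$ and every $c>0$, Zhou and Zhu \cite{ZZ} found one almost embedded critical point by min-max theory. The twin bubble conjecture of Zhou \cite{Z} asks for a second one. Dey \cite{D} obtained many solutions for small $c$, and Mazurowski and Zhou \cite{MZ} obtained infinitely many for generic metrics when half the volume is prescribed in place of $c$.

Suppose now that a compact Lie group $G$ acts on $M$ by isometries. If all orbits have codimension between $3$ and $7$, there are infinitely many invariant minimal hypersurfaces, by work of Li and Wang \cite{LW}. Much less is known for $c>0$. Wu and Wang \cite{WW} constructed one almost embedded invariant solution when $n+1\le7$, the cohomogeneity is at least $3$, and the non-principal orbits form a submanifold of dimension at most $n-2$. Wang \cite{W2} has since developed equivariant min-max theory for prescribed mean curvature without the last condition. The arguments that give infinitely many minimal hypersurfaces use the symmetry $\Om\mapsto M\setminus\Om$ of the area, which $\Ac$ does not have.

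We ask whether there are nevertheless infinitely many invariant solutions for a fixed $c$, and whether they can be taken embedded. Call an invariant minimal hypersurface \emph{$G$-nondegenerate} if it has no nonzero $G$-invariant normal Jacobi field.

\begin{theorem}\label{T:main}
Let a compact Lie group $G$ act isometrically on $M^{n+1}$ with ${\rm Cohom}(G)\ge4$. Let $\Si$ be a smooth, closed, embedded, $G$-invariant, $G$-nondegenerate minimal hypersurface with $\Si/G$ connected. Then for every $c>0$ there are $G$-invariant domains $\Om_j$ such that
\begin{itemize}
\item[(i)] $\partial\Om_j$ is smooth, closed and embedded, with constant mean curvature $c$;
\item[(ii)] $\mH^{n+1}(\Om_j)\to0$, and $|\partial\Om_j|\to2|\Si|$ as varifolds;
\item[(iii)] $\partial\Om_j$ consists of two sheets over $\Si$ joined by catenoidal necks along $N_j$ principal orbits of $\Si$, where $N_j\to\infty$.
\end{itemize}
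\end{theorem}

Here $n$ is arbitrary, $\Si$ may be one-sided, and the action may have singular and exceptional orbits of any kind.

\begin{corollary}\label{C:generic}
Suppose $4\le{\rm codim}(G\cdot x)\le7$ for all $x\in M$. For a generic $G$-invariant metric and every $c>0$, there are infinitely many smooth, closed, embedded, $G$-invariant hypersurfaces of constant mean curvature $c$.
\end{corollary}

By a \emph{reflection} we mean an isometric involution whose fixed set has a component of codimension one.

\begin{corollary}\label{C:mirror}
Suppose ${\rm Cohom}(G)\ge4$ and $G$ commutes with a reflection of $M$. Then the conclusion of Corollary \ref{C:generic} holds, with no genericity assumption and no upper bound on the dimension or the cohomogeneity.
\end{corollary}

For example, this applies to $S^{n+1}$ with any closed $G\subset O(n+1)$ of cohomogeneity at least $3$ on $S^n$, and to $N\times S^1$ for any closed $G$-manifold $N$ of cohomogeneity at least $3$. We do not treat cohomogeneity $3$, where the necks have logarithmic ends, or degenerate $\Si$. So the question remains open for a general invariant metric, and our results do not contain those of \cite{WW}.

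\medskip
Doubling constructions go back to Kapouleas and Yang \cite{KY} for minimal surfaces (see also \cite{KM}), and to Butscher and Pacard \cite{BP} for CMC hypersurfaces in spheres. In general manifolds, Pacard and Sun \cite{PS} and Mazurowski \cite{Ma} constructed CMC doublings with small $c$. The closest work to ours is that of Chu and Stern \cite{CS}, who locate the necks of minimal doublings in dimension three by extremizing an interaction energy. We also borrow two ideas from semilinear equations: maximizing over configurations with very many points, as in Lin, Ni and Wei \cite{LNW}, and adding a penalty that is later shown to vanish, as in del Pino and Felmer \cite{dPF}.

The group action causes the main difficulties. For fixed $c$ the necks must become dense in $\Si$, so they approach the singular orbits, where the orbits collapse at several different rates. A neck of height $\tau$ along an orbit of volume $\rho$ and codimension $k$ in $\Si$ has energy proportional to $\rho\tau^k$. In equilibrium these energies agree, so the heights are proportional to $\rho^{-1/k}$, which is unbounded. We show by a polynomial inequality for $\rho$ that the two sheets cannot follow this profile, so the necks stop before the geometry degenerates. Near an exceptional orbit a neck can also collide with itself. We exclude this by computing the energy of one neck to second order.

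We use no global approximate solution. Instead we consider the set of all exact solutions with pinned necks, and maximize the energy minus a fixed price per neck. Adding or removing a single neck then shows that no constraint is active at the maximum.

\subsection{Outline}
Section \ref{S:pre} collects facts on orbits and on the catenoid. In Section \ref{S:states} we set up the constrained problem and prove a priori estimates. Section \ref{S:def} contains the linear theory. In Section \ref{S:surgery} we remove and add necks. The main results are proved in Section \ref{S:proof}.

\section{Preliminary}\label{S:pre}

\subsection{Basic notation}
Replace $\Si$ by its unit normal bundle and $G$ by $G\times\mathbb Z_2$. We may then work in $\Si\times(-\delta_0,\delta_0)$ with a metric $g_t+dt^2$, where $G$ acts by $(x,t)\mapsto(g\cdot x,\pm t)$. Invariant domains descend to $M$. A function on $\Si$ is \emph{odd} if it transforms like $t$. Every object below is compatible with the action.

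The graph of $u$ has area $\int_\Si A(x,u,\nabla u)$, where
\[
A(x,u,p)=J(x,u)\big(1+|p|^2_{g_u}\big)^{1/2},\qquad J=1-\tfrac12Vu^2+O(u^3).
\]
By hypothesis, the Jacobi operator $L_\Si=\Delta+V$ is invertible on odd functions. The principal orbits of $\Si$ have codimension $k={\rm Cohom}(G)-1\ge3$ in $\Si$ and dimension $\ell=n-k$. We write $B_R(x)$ for balls in $\Si$, and $T_R(O)$ for the tube of radius $R$ about an orbit $O$.

The construction has one parameter $d\to0$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $d$ or on the configuration of necks, and $o(\cdot)$ is uniform in the configuration. For divergence form operators with bounded coefficients on small balls, we use the local maximum principle and the weak and full Harnack inequalities \cite[Chapter 8]{GT}. We also use that their Green's functions are bounded by a multiple of the Euclidean kernel, and are comparable to it in the interior \cite{St}.

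\subsection{Geometry of the orbits}
Fix an ${\rm Ad}$-invariant inner product on $\mathfrak g$. Let $\sigma_1\ge\dots\ge\sigma_\ell$ be the largest singular values of the infinitesimal action $\mathfrak g\to T_x\Si$. Put $r=\sigma_\ell$, and let $\rho$ be the constant multiple of $\sigma_1\cdots\sigma_\ell$ that equals $\mH^\ell(G\cdot x)$ on principal orbits. If $\ell=0$, put $r=1$. Both $r$ and $\rho$ vanish exactly on the singular orbits, that is, those of dimension less than $\ell$. Clearly $r^\ell\lesssim\rho\lesssim1$.

\begin{lemma}\label{L:orbits}
There are $\delta,\alpha>0$ such that the following hold for $R\le\delta$.
\begin{itemize}
\item[(i)] If $R\le\delta r(x)$, then $B_R(x)$ lies in a chart $(y,z)\in\R^k\times\R^\ell$ in which each orbit is a union of \emph{plaques} $\{y={\rm const}\}$. After rescaling to unit size, the metric and $\rho/\rho(x)$ differ from the Euclidean metric and from $1$ by $O(R/r(x))$ in $C^3$.
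\item[(ii)] $\mH^\ell(O\cap B_R)\lesssim R^\ell$ for every principal orbit $O$. In particular, $O$ has boundedly many plaques in a chart.
\item[(iii)] We have $r(x)\gtrsim\min\{1,\dist(x,\text{singular orbits})\}$. The normal injectivity radius of $G\cdot x$ is $\gtrsim\min\{1,\dist(x,\text{non-principal orbits})\}$. Every ball $B_R$ contains a point at distance $\gtrsim R$ from the non-principal orbits.
\item[(iv)] $\avg_{B_R}\rho^{-\alpha}\lesssim(\sup_{B_R}\rho)^{-\alpha}$. If $B_{R'}(x)$ meets a singular orbit and $R'\le R/2$, then $\rho(x)\lesssim(R'/R)^{1/2}\sup_{B_R(x)}\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the Killing fields given by the singular vectors at $x$, and divide them by $\sigma_1(x),\dots,\sigma_\ell(x)$. They are orthonormal at $x$, they span the orbits nearby, and their derivatives are $O(1/r(x))$. The Killing fields vanishing at $x$ are $O(R)$ on $B_R(x)$. So (i) follows from the Frobenius theorem.

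By the slice theorem and compactness, it suffices to prove the rest for an orthogonal representation $W$ of a compact group $H$. Its orbits are fibres of one polynomial map, so (ii) follows from the formulas of Crofton and B\'ezout. Write $W=W^H\oplus W'$. The first two assertions of (iii) follow by homogeneity from the same assertions on the unit sphere of $W'$, and hence by induction on the dimension. The non-principal set lies in the zero set of a nonzero polynomial. By Markov's inequality, a point where the modulus of this polynomial is largest on $\overline{B_{R/2}}$ is at distance $\gtrsim R$ from its zeros.

Finally, $\rho^2$ is comparable to a polynomial $Q$, the sum of the squared $\ell\times\ell$ minors of the infinitesimal action. So (iv) follows from Markov's inequality and from $\avg_B|Q|^{-a}\lesssim(\sup_B|Q|)^{-a}$, which holds for $a\deg Q<1$ \cite{RS}.
\end{proof}

Let $O$ be principal and $s\le\delta r(O)$. By (i) and (ii), $T_s(O)\cap B_R$ has volume $\lesssim s^kR^\ell$ for $R\ge s$. Since $k\ge3$, summing over dyadic $R$ gives
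\begin{equation}\label{E:pot}
\int_{T_s(O)}\dist(x,\cdot)^{j-n}\lesssim s^j\quad(j=1,2),\qquad\int_{T_s(O)}v^2\lesssim s^2\|v\|^2_{H^1(\Si)}.
\end{equation}
For the last inequality, solve $(1-\Delta)u=1_{T_s(O)}$, note that $0<u\lesssim s^2$, and test with $v^2/u$.

Near $O$ we describe an invariant hypersurface by its \emph{profile} in the variables $(y,t)\in\R^k\times\R$, where $y$ is the normal coordinate to $O$. Its area is the area of the profile in the quotient metric, weighted by the orbit volume.

\subsection{The catenoid}
Let $\Ga>0$ be the fundamental solution of $-\Delta$ on $\R^k$. The catenoid asymptotic to the planes $t=\pm1$ is $\C=\{|t|=U(|y|)\}$, where $U=1-\gamma\Ga+O(|y|^{4-3k})$ and $\gamma>0$. Put $\kappa=2\gamma/k$. Then
\begin{equation}\label{E:area}
\Area(\C\cap\{|y|<L\})=2\,|\{|y|<L\}|+\kappa-\gamma^2\int_{|y|>L}|\nabla\Ga|^2+o(L^{2-k}).
\end{equation}
The constant $\kappa$ is found by applying the first variation formula to the position field.

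Let $\nu_t$, $\nu_e$ and $\zeta$ be the Jacobi fields of vertical translation, horizontal translation by $e$, and dilation. They span all Jacobi fields that are $O(|y|^{1/2})$; compare \cite{KP}. Indeed, in the expansion in spherical harmonics, $\nu_t$ and $\zeta$ span degree $0$. In degree $1$ the second solution is a rotation, which grows linearly. In higher degrees such a field decays, and then vanishes by comparison with the positive radial part of $\nu_e$.

On the upper sheet, the vertical speed of $\zeta$ is $Z=U-|y|U'$. Fix $R_0$ so large that $|y|\ge R_0/8$ lies outside the waist, and that there $Z>0$, $Z'>0$ and $(U/|y|)'<0$. Fix a smooth nondecreasing $\omega$ such that $\omega(U/|y|)$ equals $1$ near $|y|=R_0/4$ and $0$ near $|y|=R_0/2$. For a profile close to $\tau\C$, whose two sheets are at vertical distance $2w$, put
\begin{equation}\label{E:Phi}
\Phi=\int_{R_0\tau/4<|y|<R_0\tau/2}\omega\big(w/|y|\big)\,\frac{y}{|y|^{k+1}}\,dy\in\R^k.
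\end{equation}
This integral is unchanged by small changes of $\tau$ in the limits. It vanishes on rotationally symmetric profiles. Its differential at $\C$ has the form $f\mapsto\int f\psi_0$. The map $e\mapsto\int\nu_e\psi_0$ is a nonzero multiple of the identity, because $\omega'\ge0$ and $U'>0$.

Let $\C_0=\C\cap\{|y|\le3R_0\}$ and $\C_\La=\C\cap\{|y|\le2\La\}$. For $f$ on $\C_\La$ put
\[
\|f\|=\sup\big(|y|^{-1/2}|f|+|y|^{1/2}|\nabla f|\big),\qquad[f]=\sup_{\La\le|y|\le2\La}|y||\nabla f|.
\]

\begin{lemma}\label{L:cat}
Let $\La\to\infty$, and suppose $\mathcal Lf=g+\alpha\cdot\psi$ on $\C_\La$ with $\alpha\in\R^k$. Assume that $\psi=\psi_0+o(1)$ is supported in $\C_0$, and that the coefficients of order $j$ of $\mathcal L$ differ from those of the Jacobi operator by $o(|y|^{j-2})$. Then
\[
\|f\|+|\alpha|\lesssim\La^{-1/2}[f]+\sup|y|^{3/2}|g|+\Big|\int f\psi_0\Big|+\Big|\int_{\C_0}f\nu_t\Big|+\Big|\int_{\C_0}f\zeta\Big|.
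\]
\end{lemma}

\begin{proof}
Testing the equation with $\psi_0$ and using the local $W^{2,2}$ estimate gives $|\alpha|\lesssim\|f\|+\sup|g|$. If the lemma fails, there is thus a sequence with $\|f\|=1$ and right-hand side tending to zero. There are points $y_j$ at which $|y|^{1/2}|\nabla f|\gtrsim1$, or which lie in $\C_0$ and satisfy $|f|\gtrsim1$. Necessarily $|y_j|\le\La$.

If $y_j$ stays bounded, we get a nonzero limit on $\C$ which is $O(|y|^{1/2})$. Pairing its equation with $\nu_e=O(|y|^{1-k})$ gives $\alpha=0$. So the limit is a combination of $\nu_t,\zeta,\nu_e$, and the three integral conditions force it to vanish.

If $|y_j|\to\infty$, rescale by $|y_j|$. The limit is a nonzero harmonic function, bounded by $|y|^{1/2}$. It is defined on $\R^k\setminus\{0\}$, or on a punctured ball and is then constant on an annulus. Both are impossible.
\end{proof}

\section{The constrained problem}\label{S:states}

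\subsection{Parameters}
Put
\begin{gather*}
\La=|\log d|^4,\qquad\eta=\La^{-1},\qquad\ep=\eta^{k-2},\qquad\ep_1=\delta_1\ep,\qquad\delta_1=\gamma\Ga(21)/4,\\
\theta=d\,\rho^{-1/k},\qquad\lambda=\kappa d^k=\kappa\rho\theta^k,\qquad\Si_d=\{\theta\le\La r^2\}.
\end{gather*}
Thus $\theta$ is the height at which a neck has energy $\lambda$. A quantity is \emph{negligible}, and is denoted by $\n$, if it is $O(d^a)$ for a fixed $a>0$. Negligible quantities absorb all powers of $\La$.

On $\Si_d$ we have $\theta\lesssim d(\La/\theta)^{\ell/2k}$. So $\theta$ and $\theta/r\le(\La\theta)^{1/2}$ are negligible there. By Lemma \ref{L:orbits}(i), at scales up to $\La^C\theta$ about a point of $\Si_d$ the geometry is Euclidean, and $\rho$ and $\theta$ are constant, up to negligible relative errors.

Fix a smooth convex function $\pi_0$ of linear growth, which vanishes exactly on $(-\infty,0]$ and has $\pi_0(1)=1$. For a domain $\Om$, let $2w(x)$ be the length of its fibre over $x\in\Si$. Define
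\begin{gather*}
\pi(s)=\La^{2k}\pi_0\Big(\frac{s-1-\ep_1}{\ep_1}\Big),\qquad P(x,w)=\int_0^w\pi\big(s/\theta(x)\big)\,ds,\\
\E(\Om)=\Ac(\Om)+2\int_\Si P(x,w).
\end{gather*}
The penalty vanishes where $w\le(1+\ep_1)\theta$. We abbreviate $\pi(w/\theta)$ to $\pi$.

\subsection{States}
A finite, possibly empty, union $X$ of principal orbits in $\Si_d$ is \emph{admissible} if the open tubes $T_{10\La\theta(O)}(O)$, $O\subset X$, are embedded by the normal exponential map and pairwise disjoint. Let $N(X)$ be the number of orbits. Each tube has volume $\asymp(\La d)^k$. A principal orbit tending to an exceptional one has plaques that approach each other. So for fixed $d$ the admissible sets form a compact family.

\begin{definition}\label{D:slab}
A smooth invariant domain $\Om$ is an \emph{$X$-slab} if the following hold.
\begin{itemize}
\item[(a)] For each $O\subset X$ there are $0<\tau_O\le2\theta(O)$ and $t_O$ such that, near $O$, the map $(y,t)\mapsto(y,t-t_O)/\tau_O$ takes the profile of $\partial\Om$ to the normal graph of a function $f_O$ on $\C_\La$, with
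\[
\|f_O\|\le\eta^{1/4},\qquad\int_{\C_0}f_O\nu_t=\int_{\C_0}f_O\zeta=0.
\]
We call $T_{\La\tau_O}(O)$ the \emph{cell} and $T_{3R_0\tau_O}(O)$ the \emph{core} of $O$.
\item[(b)] Off the cells, $\Om=\{|t-m|<w\}$, where
\[
0<w\le2\theta,\qquad|m|+w\le\eta,\qquad|\nabla m|+|\nabla w|\le\eta^{1/2}.
\]
\end{itemize}
\end{definition}

By the implicit function theorem, $\tau_O$ and $t_O$ depend continuously on $\Om$. The graphs $u_\pm=m\pm w$ extend to $|y|\ge R_0\tau_O/8$. Let $\Phi_O$ be the quantity \eqref{E:Phi} at $O$. The constraint $\Phi_O=0$ pins the neck at $O$.

\begin{definition}\label{D:state}
A \emph{forcing} is a pair $h=(h_+,h_-)$ of smooth functions supported in an embedded tube $T_{L\tau_*}(O_*)$ about a principal orbit $O_*\subset\Si_d$, where
\[
d^3\le\tau_*\le2\theta(O_*),\qquad\La^{1/(2k-3)}\lesssim L\le\La^2,\qquad|h|\lesssim L^{-k}\tau_*^{-1}.
\]
We require $\spt h$ to miss the tubes $T_{10\La\theta}(O)$, $O\subset X$, and to have distance at least $L\tau_*/4$ from the cores. A \emph{state with forcing $h$} is a pair $(X,\Om)$, where $X$ is admissible and $\Om$ is an $X$-slab that is critical for
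\[
\E-\int(h_+u_++h_-u_-)
\]
among invariant domains with $\Phi_O=0$ for all $O\subset X$. If $h=0$, we call it an \emph{unforced state}, and terms involving $L$ are then omitted.
\end{definition}

The constants implied in this definition are arbitrary but fixed. Note that
\begin{equation}\label{E:L}
L^{2-k}\lesssim\La^{-1/3},\qquad L^{1-k}=o(\eta^{1/2}),\qquad\|h\|_{L^1}\le\n.
\end{equation}

\subsection{The equations}
Outside the tubes $T_{R_0\tau_O}(O)$ the multipliers do not appear, and
\begin{equation}\label{E:EL}
-\Div A_p(u_\pm)+A_u(u_\pm)=\pm\big(cJ(u_\pm)-\pi\big)+h_\pm.
\end{equation}
Subtracting the two equations gives
\begin{equation}\label{E:w0}
\mathcal Pw:=\Div(a\nabla w+bw)+b'\cdot\nabla w+b''w=\pi-c+O(|m|+w+|h|),
\end{equation}
with bounded coefficients and $a$ uniformly elliptic.

We extend this equation across the necks by truncation. In the core of $O$ put $\tw=\beta(w)$. Here $\beta$ is convex, constant below $\tau_OU(3R_0/2)$, equal to the identity above $\tau_OU(2R_0)$, and $\beta''\lesssim1/\tau_O$. Elsewhere put $\tw=w$. Then $\tw\ge w$. Since $|\nabla w|\asymp1$ where $\beta''\ne0$, on all of $\Si$ we have
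\begin{equation}\label{E:w}
\Div(a\nabla\tw+\tilde b\tw)=\mu+\chi(\pi-c)+O(|m|+\tw+|\nabla\tw|+|h|).
\end{equation}
Here $\tilde b$ is bounded, $0\le\chi\le1$, and $\chi=1$ off the cores. The function $\mu\ge0$ is supported in the cores, and $\int\mu\,dy=(\gamma+o(1))\tau_O^{k-1}$ around each plaque of $O$.

Adding the equations \eqref{E:EL} gives
\begin{gather}
L_\Si m=\Div F+g+O(|h|),\label{E:m}\\
|F|\lesssim|\nabla m|\big(|\nabla m|^2+|\nabla w|^2\big)+(|m|+w)\big(|\nabla m|+|\nabla w|\big),\notag\\
|g|\lesssim m^2+w+|\nabla m|^2+|\nabla w|^2.\notag
\end{gather}
Vertical translation changes neither the penalty nor $\Phi_O$. So the first variation along $\partial_t$ expresses the net flux of $A_p(u_+)+A_p(u_-)$ out of a core as
\begin{equation}\label{E:flux}
\int_{\partial\Om}\Div_{\partial\Om}\partial_t-c\int_\Om\Div\partial_t=O(\rho\tau_O^k),
\end{equation}
both integrals being taken over the part above the core. Hence this flux field extends to the core as a bounded field with bounded divergence. We cut $m$ off to the constant $t_O$ inside the core. Then \eqref{E:m} holds on all of $\Si$, with $F,g=O(1)$ in the cores.

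\subsection{A priori estimates}
Put $D_O=1-\tau_O/\theta(O)$ and $D=\max\{0,\max_OD_O\}$. Let $\Theta=\sup\tw/\theta$, and let $\mathfrak s$ be the supremum of $|\nabla m|$ off the cells.

\begin{proposition}\label{P:apriori}
Every state with forcing satisfies the following.
\begin{itemize}
\item[(i)] $|m|+\tw\le\n$ and $\Theta\le1+o(1)$. Where $\theta\ge\La r^2/2$ we have $\tw=o(\theta)$.
\item[(ii)] $\sum_O\rho\tau_O^{k-1}\lesssim1$ and $\int|\nabla\tw|^2\le\n$. So the tubes $T_{3\La\tau_O}(O)$ have negligible total volume.
\item[(iii)] $|\nabla m|+|\nabla w|=o(\eta^{1/2})$ off the cells, $\|f_O\|\lesssim\eta^{1/2}$, and $\theta^2\lesssim\tau_O\le(1+o(1))\theta$.
\end{itemize}
An unforced state also satisfies
\begin{itemize}
\item[(iv)] $\Theta\le1+3\ep_1$, $\|f_O\|\lesssim\eta^{1/2}(D+\ep)$, and $\La\mathfrak s=o(D+\ep)$.
\end{itemize}
In particular, all inequalities in Definition \ref{D:slab} are strict for small $d$.
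\end{proposition}

\begin{proof}
{\bf Step 1: the height near singular orbits.}
The right-hand side of \eqref{E:w} is at least $-C(1+|h|)$. By \eqref{E:pot}, the potential of $|h|$ is $O(L^{2-k}\tau_*)$. If $B_{2R}$ meets $\spt h$, then either $\theta\asymp\theta(O_*)$ on $B_{2R}$, or $R\gtrsim r(O_*)$ and so $\tau_*\lesssim\La R^2$. Now apply the local maximum principle with exponent $k\alpha$, together with \eqref{E:L} and Lemma \ref{L:orbits}(iv). For every small ball this gives
\begin{equation}\label{E:remez}
\sup_{B_R}\tw\lesssim(1+\Theta)\inf_{B_{2R}}\theta+\La^{2/3}R^2.
\end{equation}
By Lemma \ref{L:orbits}(iii), $\inf_{B_R}\theta\lesssim dR^{-\ell/k}$. Taking $R$ to be a small power of $d$ gives $\tw\le(1+\Theta)\n$.

Suppose $\theta(x)\ge\La r(x)^2/2$. Then $r(x)$ is negligible, so a singular orbit lies within distance $Cr(x)$. Take $R=\La^{1/10}r(x)$ in \eqref{E:remez}. Lemma \ref{L:orbits}(iv) gives $\inf_{B_{2R}}\theta=o(\theta(x))$, and hence $\tw(x)=o((1+\Theta)\theta(x))$.

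{\bf Step 2: the maximal height.}
Assume $\Theta\ge1$. By Step 1, $\Theta$ is attained at some $x_0\in\Si_d$. Put $\theta_0=\theta(x_0)$, $R=\La^{-k}\theta_0^{1/2}$ and $\delta'=\La^{1/2-k}=o(\ep)$. On $B_R(x_0)$ we have $\theta=(1+O(\delta'))\theta_0$. So
\[
z=(1+C\delta')\Theta\theta_0-\tw
\]
is nonnegative there, and $z(x_0)\lesssim\delta'\Theta\theta_0$. By \eqref{E:w}, $-\Div(a\nabla z)$ equals $\mu+\chi\pi$, up to terms whose potential is $O(\delta''\Theta\theta_0)$, where $\delta''=\delta'+L^{2-k}$. We work in the variable $y$ of a chart centred at $x_0$. Green's representation and the weak Harnack inequality give
\begin{equation}\label{E:green}
\avg_{|y|<R/2}z+\int_{|y|<R/2}\Ga(y)(\mu+\chi\pi)\,dy\lesssim\delta''\Theta\theta_0.
\end{equation}
Thus $\tw\ge(1-C\delta'')\Theta\theta$ on half of this ball, while the cores fill only a fraction $O(\eta^k)$ of it. If $(1-C\delta'')\Theta\ge1+2\ep_1$, the integral is $\gtrsim\Theta\La^{2k}R^2=\Theta\theta_0$, which contradicts \eqref{E:green}. Hence $\Theta\le1+2\ep_1+O(\delta'')$. This proves the bounds on $\Theta$ and $\tw$ in (i) and (iv).

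{\bf Step 3: the height near a neck.}
Let $\tau=\tau_O$. We claim that
\begin{equation}\label{E:tube}
w\lesssim\tau+\La^C|y|^2\quad\text{for }R_0\tau\le|y|\le8\La\theta.
\end{equation}
Extend $\mathcal P$ by the Laplacian to $|y|<R_0\tau$. On the ball $|y|<R$, let $H\asymp1$ solve $\mathcal PH=0$ with boundary value $1$, and let $\mathcal G$ be the Green's function with pole at $0$. Put $w_R=\min_{|y|=R}w$. Comparison on $R_0\tau<|y|<R$ gives
\[
w\ge w_R(H-C\tau^{k-2}\mathcal G)-\La^CR^2.
\]
At $|y|=K\tau$, with $K$ a large constant, the bracket is $\gtrsim1$ and $w\lesssim\tau$. So $w_R\lesssim\tau+\La^CR^2$, and Harnack's inequality gives \eqref{E:tube}.

If $\tau/\theta$ is small, \eqref{E:tube} shows that $\pi=0$ in this region, so $\mathcal Pw\le-c/2$. Repeat the comparison with $w_RH$ replaced by the solution of $\mathcal PH=-c/2$ that vanishes on $|y|=\La\theta$. This gives $\tau\gtrsim\theta^2$.

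{\bf Step 4: the middle hypersurface.}
Testing \eqref{E:w} with $1$ and with $\tw$ gives (ii). Fix $q>n$. Since $|\nabla\tw|\lesssim1$, the function $\nabla\tw$ is negligible in $L^q$. So is the potential $\int|h|\dist(x,\cdot)^{1-n}$, because it is bounded and has negligible $L^1$ norm. The operator $L_\Si$ is invertible on odd functions, so \eqref{E:m} gives
\[
\|m\|_{W^{1,q}}\le o(1)\|m\|_{W^{1,q}}+\n.
\]
Hence $m$ and the $t_O$ are negligible, which completes (i).

{\bf Step 5: slopes.}
Suppose $\Delta u=\Div F+g$ on $B_\varrho(x)$, and $F$ has $C^{1/2}$ norm at most $d^{-C}$ on $B_{d^C}(x)$. Differentiating Green's formula and summing over dyadic annuli gives
\begin{equation}\label{E:CZ}
|\nabla u(x)|\lesssim\frac{\sup|u|}{\varrho}+|\log d|\sup_{R\le\varrho}\avg_{B_R(x)}|F|+\int_{B_\varrho(x)}|g|\dist(x,\cdot)^{1-n}+d.
\end{equation}
Let $x$ lie off the cells. The H\"older hypothesis then holds in both applications below, by interior estimates for \eqref{E:EL}, since $\tau_O,\tau_*\ge d^3$.

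First take $u=w$ and $\varrho=\min\{\dist(x,X)/2,d^a\}$, where $a$ is so small that $d^{-a}\sup w$ is negligible. In this case $|F|\lesssim\eta^{3/2}$ and $|g|\lesssim\La^C+|h|$. Also $\sup_{B_\varrho}w\lesssim\eta\varrho$. This follows from \eqref{E:tube} if $x$ lies in a tube $T_{5\La\theta}(O)$, and otherwise from \eqref{E:remez} on a ball that reaches the nearest neck. Thus $|\nabla w|\lesssim\eta+L^{1-k}$, and $|\nabla w|\lesssim\eta$ in the tubes $T_{5\La\theta}(O)$.

Next take $u=m$, with $\varrho$ fixed. Off the cells, $|F|\lesssim\eta\mathfrak s+\n$. In a cell, measuring $y$ in units of $\tau_O$, we have
\[
|\nabla m|\lesssim\|f_O\||y|^{-1/2},\qquad|\nabla w|\lesssim|y|^{1-k}+\|f_O\||y|^{-1/2}.
\]
So the average of $|F|$ over the cell is $\lesssim\eta^k+\eta^{3/2}\|f_O\|^3$, and this bound holds pointwise in the outer half of the cell. The function $g$ is bounded and negligible in $L^1$. Therefore
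\begin{equation}\label{E:tilt}
|\nabla m(x)|\lesssim|\log d|\big(\eta\mathfrak s+\eta^k+\eta^{3/2}\max_O\|f_O\|^3\big)+\int|h|\dist(x,\cdot)^{1-n}.
\end{equation}
The first term is $O(\eta^{5/4})$. The second is $O(L^{1-k})$. In the tubes $T_{5\La\theta}(O)$ the second is even $O(\eta^{k-1})$, since they lie at distance $\gtrsim\La\tau_*$ from $\spt h$. By \eqref{E:L} this proves the slope bound in (iii). It also shows that $[f_O]\lesssim1$.

{\bf Step 6: necks.}
After rescaling by $\tau_O$, the curvature, the orbit volume, $c$ and $\pi$ contribute only negligible terms to the equation of the profile. So $f_O$ solves an equation as in Lemma \ref{L:cat} with $g=\n$. The constraint $\Phi_O=0$ gives $\int f_O\psi_0=O(\|f_O\|^2)$. Hence
\begin{equation}\label{E:neck}
\|f_O\|+|\alpha|\lesssim\eta^{1/2}[f_O]+\n\lesssim\eta^{1/2}.
\end{equation}
Evaluating $w$ at $|y|=\La^{1/2}\tau_O$ gives $\tau_O\le(1+o(1))\theta$. This completes (iii).

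Finally let $h=0$. We claim that $[f_O]\lesssim D+\ep+\La\mathfrak s$. This is clear if $\tau_O\le\theta/2$. Otherwise consider $z=(1+4\ep_1)\theta(O)-\tw$. On $T_{10\La\theta}(O)$ it is a nonnegative supersolution, up to an error $\n\theta$. For small $\delta>0$, \eqref{E:neck} gives
\[
z\lesssim\big(D+\delta^{2-k}\ep+\delta^{1/2}[f_O]\big)\tau_O\quad\text{on }|y|=\delta\La\tau_O.
\]
By the weak Harnack inequality and interior estimates, $|y||\nabla w|$ obeys the same bound on $\La\le|y|/\tau_O\le2\La$, with a constant independent of $\delta$. Fixing $\delta$ small proves the claim. By \eqref{E:tilt} and \eqref{E:neck},
\[
\La\mathfrak s\lesssim|\log d|\big(\eta^{k-1}+\eta^2\max[f_O]^3\big)=o\big(\ep+\max[f_O]\big).
\]
So $\max[f_O]\lesssim D+\ep$, and (iv) follows.
\end{proof}

For fixed small $d$, the unforced states form a compact set in the smooth topology. Indeed, the $\tau_O$ are bounded below, and elliptic estimates apply. In a limit, $w$ cannot vanish off the cores, because $\mathcal Pw<0$ where $w$ is small.

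\section{Deformation of states}\label{S:def}

\subsection{The linearized problem}
We parametrize hypersurfaces near $\partial\Om$ along an invariant transverse field which is vertical except near the waists. The linearized constrained problem is then Fredholm of index zero. For a normal variation $\varphi$, let $v=(v_+,v_-)$ be the variations of $u_\pm$ off the cores. Extend $v$ into each core by reflecting it and cutting it off to its mean over a collar. This increases the $H^1$ norm by at most a fixed factor.

\begin{proposition}\label{P:linear}
At a state with forcing $h$, let $\varphi$ solve the linearized constrained problem with right-hand side $e=(e_+,e_-)$ supported in $\spt h$. For small $d$,
\[
\|v\|_{H^1(\Si)}\lesssim\|e\|_{H^{-1}(\Si)},
\]
and the linearized problem is uniquely solvable.
\end{proposition}

\begin{proof}
Put $\dot w=(v_+-v_-)/2$. Off the cores,
\begin{equation}\label{E:lin}
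-\Div(a_\pm\nabla v_\pm+b_\pm v_\pm)+b_\pm\cdot\nabla v_\pm+q_\pm v_\pm\pm\frac{\pi'}{\theta}\dot w=e_\pm.
\end{equation}
The coefficients $a_\pm,b_\pm,q_\pm$ are bounded, and $a_\pm$ is uniformly elliptic. As $d\to0$ they tend in measure to $I$, $0$ and $-V$.

{\bf Step 1: one neck.}
Write $\tau=\tau_O$, and decompose
\[
\varphi=\beta_1\langle\partial_t,\nu\rangle+\beta_2\zeta+\varphi',
\]
with $\varphi'$ orthogonal to $\nu_t$ and $\zeta$ on $\C_0$. Vertical translation preserves $w$, and changes the mean curvature at rate $O(1/\tau)$. So the rescaled linearized operator sends $\langle\partial_t,\nu\rangle$ to $O(\tau)$. It sends $\zeta$ to $o(|y|^{-2})$. The zeroth order terms that come from the penalty and from the multiplier are small, by \eqref{E:neck}. Let $B$ be the supremum of $\La\tau|\nabla v|$ on $\La\le|y|/\tau\le2\La$. Lemma \ref{L:cat} gives
\begin{equation}\label{E:phi}
\|\varphi'\|\lesssim\eta^{1/2}B+o(|\beta_2|)+\La^C\tau|\beta_1|.
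\end{equation}

Multiply \eqref{E:lin} by $v_\pm$, add, and integrate. The core of $O$ contributes $\sum_\pm\oint v_\pm n_\pm$ to the left-hand side, where $n_\pm$ is the radial component of $a_\pm\nabla v_\pm+b_\pm v_\pm$. On the boundary of the core,
\[
v_\pm-\beta_1=\pm\beta_2Z+o(\beta_2)+O(\|\varphi'\|)
\]
in rescaled $C^1$, and $ZZ'>0$. Differentiating the left-hand side of \eqref{E:flux} gives
\begin{equation}\label{E:dflux}
\Big|\oint(n_++n_-)\Big|\lesssim\rho\big(\tau^k|\beta_1|+\tau^{k-1}(|\beta_2|+\|\varphi'\|)\big).
\end{equation}
So for some $c_0>0$, the contribution of the core is at least
\[
\rho\tau^{k-2}\big(c_0(\beta_2^2+\|\varphi'\|^2)-C\eta B^2-\La^C\tau^2\beta_1^2\big).
\]

{\bf Step 2: summation.}
Let $Y_O$ be the annular tube $\La/2\le|y|/\tau\le3\La$. Interior estimates give
\[
\rho(\La\tau)^{k-2}B^2\lesssim\int_{Y_O}\big(|\nabla v|^2+\La^Cv^2\big),\qquad\rho\tau^k\beta_1^2\lesssim\int_{Y_O}v^2+\rho\tau^k\big(\beta_2^2+\La\|\varphi'\|^2\big).
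\]
The $Y_O$ have negligible total volume. By the Sobolev inequality, $\sum\int_{Y_O}v^2\le\n\|v\|^2_{H^1}$. So the negative terms can be absorbed, and
\begin{equation}\label{E:garding}
\int|\nabla v|^2+\int\frac{\pi'}{\theta}\dot w^2+\sum_O\rho\tau^{k-2}\big(\beta_2^2+\|\varphi'\|^2\big)\lesssim\|v\|_{L^2}^2+\|e\|^2_{H^{-1}}.
\end{equation}
Here $\pi=\pi'=0$ in the cores, by Proposition \ref{P:apriori}(iii).

{\bf Step 3: the limit.}
If the estimate fails, there is a sequence $d\to0$ with $\|v\|_{L^2}=1$ and $\|e\|_{H^{-1}}\to0$. By \eqref{E:garding} we may assume that $v$ converges weakly in $H^1$ and strongly in $L^2$. Test \eqref{E:w} with $\dot w^2$. Since $\nabla\tw\to0$ in $L^n$,
\[
c\int\chi\dot w^2\le\int(\mu+\pi+C|h|)\dot w^2+o(1).
\]
Each term on the right tends to zero. For $\mu$, use $|\dot w|\lesssim|\beta_2|+\|\varphi'\|$ in the cores, \eqref{E:garding}, and $\max\tau_O\to0$. For $\pi$, use $\pi\le w\pi'/\theta$, which holds by convexity. For $h$, use \eqref{E:pot}. So $v_+$ and $v_-$ have the same limit $v_\infty$, which is odd and nonzero.

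Now add the two equations \eqref{E:lin}, so that the penalty terms cancel. Test with a smooth odd function, modified near each core so as to be locally constant on it. By \eqref{E:dflux} and the Cauchy--Schwarz inequality, the boundary terms sum to $O((\sum\rho\tau^k)^{1/2})=o(1)$. Hence $L_\Si v_\infty=0$, which contradicts $G$-nondegeneracy.

If $e=0$ then $v=0$, and by \eqref{E:garding} also $\varphi=0$. The variations of the multipliers then vanish too. Since the index is zero, the problem is uniquely solvable.
\end{proof}

\subsection{Removing the forcing}

\begin{lemma}\label{L:path}
Let $(X,\Om^1)$ be a state with forcing $h$, and suppose $w\gtrsim\tau_*$ on $\spt h$. Then it belongs to a smooth family of states $(X,\Om^\sigma)$ with forcing $\sigma h$, $0\le\sigma\le1$. The speeds $v=\partial_\sigma u$ satisfy $\|v\|^2_{H^1}\lesssim L^{2-k}\rho(O_*)\tau_*^k$, and
\begin{equation}\label{E:work}
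\E(\Om^1)-\E(\Om^0)=\int_0^1\sigma\int_\Si(h_+v_++h_-v_-)\,d\sigma=O\big(L^{2-k}\rho(O_*)\tau_*^k\big).
\end{equation}
\end{lemma}

\begin{proof}
The family can be continued locally, by Propositions \ref{P:apriori} and \ref{P:linear}. By \eqref{E:pot}, $\|h\|^2_{H^{-1}}\lesssim L^{2-k}\rho\tau_*^k$, which gives the bound on $v$. Using \eqref{E:pot} again, for each fixed $K\ge1$ we get
\begin{equation}\label{E:decay}
\avg_{T_{KL\tau_*}(O_*)}|v|^2\lesssim K^{2-k}(L^{2-k}\tau_*)^2.
\end{equation}
By interior estimates, $|v|\lesssim L^{2-k}\tau_*$ on $\spt h$. So $w\gtrsim\tau_*$ there along the whole family. The compactness argument that follows Proposition \ref{P:apriori} then applies, and the family extends to $\sigma=0$. Equation \eqref{E:work} holds because $\Om^\sigma$ is critical and the constraints do not depend on $\sigma$.
\end{proof}

\subsection{Existence of a state}

\begin{lemma}\label{L:start}
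For small $d$ there is an unforced state with $X=\emptyset$.
\end{lemma}

\begin{proof}
Consider the system $\Delta w=\pi-c$, $L_\Si m=0$. The first equation is the Euler--Lagrange equation of the convex coercive functional $\int\frac12|\nabla w|^2-cw+P$. Any solution has $\pi\not\equiv0$. So the solution is unique and nondegenerate, and $m=0$. At a minimum of $w$ we have $\pi\ge c$, so $w>0$. Steps 1 and 2 of Proposition \ref{P:apriori} used no prior bound on $\Theta$. Together with \eqref{E:CZ}, they show that this solution satisfies Definition \ref{D:slab}(b) strictly.

Join this system to \eqref{E:EL}, with $h=0$, by convex combinations. Each system on the way is quasilinear elliptic, with principal part diagonal in $(u_+,u_-)$, and has the form \eqref{E:w}, \eqref{E:m}. So Steps 1, 2, 4 and 5 of Proposition \ref{P:apriori} apply to it, as does the strong maximum principle for $w$. No solution therefore lies on the boundary of the set defined by (b), and the solutions in this set are bounded in $C^{1,1/2}$. The Leray--Schauder degree is $\pm1$ throughout, and the lemma follows.
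\end{proof}

\section{Removing and adding necks}\label{S:surgery}

For $O\subset X$, let $y_j\ne0$ be the positions of the other plaques of the same orbit $O$ within distance $\La^2\tau_O$. Put
\[
I_O=\gamma\sum_j\Ga(y_j/\tau_O).
\]
Then $I_O=O(\ep)$, by admissibility and Lemma \ref{L:orbits}(ii).

\begin{proposition}[Removing a neck]\label{P:remove}
Let $(X,\Om)$ be an unforced state, and let $O\subset X$ and $\tau=\tau_O$. Suppose that $\La^{1/(2k-3)}\lesssim L\le\La$ and $\|f_O\|\lesssim L^{3/2-k}$. Then there is an unforced state $(X\setminus O,\Om')$ with
\[
\E(\Om)-\E(\Om')=\rho(O)\tau^k\big(\kappa+O(L^{2-k})\big).
\]
If $L=\La$, the difference equals $\rho(O)\tau^k(\kappa+\gamma I_O+o(\ep))$.
\end{proposition}

\begin{proof}
Put $\ep'=L^{2-k}$ and $\xi=y/(L\tau)$. By hypothesis, $|f_O|\lesssim\ep'|\xi|^{1/2}$. By compactness, there are uniformly bounded harmonic functions $H_\pm$ on $|\xi|<3/2$, with $H_\pm(0)=0$, such that
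\[
u_\pm=t_O\pm\tau\big(1-\gamma\ep'\Ga(\xi)+\ep'H_\pm(\xi)+o(\ep')\big)
\]
in $C^2$ on compact subsets of the punctured ball. If the isotropy group exchanges the sheets, we take $H_+=H_-$.

Fix a smooth radial function $\widetilde\Ga$ that equals $\Ga$ for $|\xi|\ge1/2$. Over $|\xi|\le1/2$, replace the neck by the two graphs $t_O\pm\tau(1-\gamma\ep'\widetilde\Ga+\ep'H_\pm)$, and interpolate on $1/2\le|\xi|\le1$. In the former cell the slopes are now $O(L^{1-k})$. So by \eqref{E:L} the new domain $\Om^1$ is an $(X\setminus O)$-slab. Define $h$ as its residual in \eqref{E:EL}. Then $\spt h\subset\{|\xi|\le1\}$, and
\[
h_\pm=\pm L^{-k}\tau^{-1}\big(\gamma\Delta\widetilde\Ga(\xi)+o(1)\big).
\]
Thus $(X\setminus O,\Om^1)$ is a state with forcing $h$. Let $\Om'=\Om^0$ be given by Lemma \ref{L:path}.

We compare the energies in units of $\rho(O)\tau^k$. Up to negligible errors, only the Euclidean areas of the profiles over $|\xi|\le1$ matter. For the old profile, expand about $\C$. The linear term is a boundary term. It is $o(\ep')$, because $H_\pm$ has mean zero on spheres. The quadratic term is
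\[
\frac{\ep'}2\sum_\pm\int_{|\xi|<1}|\nabla H_\pm|^2+o(\ep'),
\]
since the bound on $\|f_O\|$ shows that $|\xi|<\delta$ contributes $O(\delta^{k-1}\ep')$. The new profile has area
\[
2\,|\{|y|<L\}|+\ep'\gamma^2\int_{|\xi|<1}|\nabla\widetilde\Ga|^2+\frac{\ep'}2\sum_\pm\int_{|\xi|<1}|\nabla H_\pm|^2+o(\ep').
\]
There is no cross term, because $\widetilde\Ga$ is radial and $H_\pm$ is harmonic. By \eqref{E:area},
\begin{equation}\label{E:cut}
\E(\Om)-\E(\Om^1)=\rho\tau^k\Big(\kappa-\ep'\gamma^2\int_{\R^k}|\nabla\widetilde\Ga|^2+o(\ep')\Big).
\end{equation}
Together with \eqref{E:work}, this proves the first assertion.

Now let $L=\La$. Along any sequence $d\to0$ and any values of $\sigma$, the functions $v_\pm/(\ep\tau)$ are bounded in $H^1_{loc}$ in the variable $\xi$. The remaining cores shrink to a locally finite set of points, which is removable. So a limit $V_\pm$ solves
\[
-\Delta V_\pm=\pm\gamma\sum_j\Delta\widetilde\Ga(\xi-\xi_j)\quad\text{on }\R^k,
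\]
where the $\xi_j$ are the finitely many limit positions of the plaques of $O$, including $\xi_0=0$. By \eqref{E:decay} and Liouville's theorem, $V_\pm=\mp\gamma\sum_j\widetilde\Ga(\xi-\xi_j)$. Then \eqref{E:work} and the mean value property give
\[
\E(\Om^1)-\E(\Om')=\rho\tau^k\ep\gamma^2\Big(\int|\nabla\widetilde\Ga|^2+\sum_{j\ne0}\Ga(\xi_j)+o(1)\Big).
\]
Adding \eqref{E:cut} proves the second assertion.
\end{proof}

\begin{proposition}[Adding a neck]\label{P:add}
Let $(X,\Om)$ be an unforced state with $D\lesssim\ep$ and $\Theta\ge1+\ep_1$. For small $d$ there is an unforced state $(X\cup O_*,\Om')$ with $\E(\Om')>\E(\Om)+\lambda$.
\end{proposition}

\begin{proof}
Let $x_0$, $\theta_0$ and $z$ be as in Step 2 of Proposition \ref{P:apriori}. Fix large constants $K\gg T\gg1$. A neck within distance $K\La\theta_0$ of $x_0$ would contribute $\gtrsim K^{2-k}\ep\theta_0$ to \eqref{E:green}, whose right-hand side is $o(\ep)\theta_0$. So there is no such neck. Harnack's inequality for $z$ then gives
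\[
w=(\Theta+o(\ep))\theta_0\quad\text{on }B_{K\La\theta_0/2}(x_0).
\]
By Proposition \ref{P:apriori}(iv), the oscillation of $m$ on this ball is $o(\ep)\theta_0$.

By Lemma \ref{L:orbits}(iii), some principal orbit $O_*$ meets $B_{K\La\theta_0/4}(x_0)$ and has normal injectivity radius at least $5T\La\theta_0$. By Proposition \ref{P:apriori}(i), $\theta<\La r^2/2$ on $O_*$. Put $\tau_*=\Theta\theta_0$ and $L=T\La$. On $T_{2L\tau_*}(O_*)$ we have $u_\pm=t_*\pm\tau_*+o(\ep)\tau_*$ in rescaled $C^2$, for a constant $t_*$.

The Dirichlet problem for the Jacobi operator on $\C\cap\{|y|\le L\}$ has an inverse bounded by a power of $L$. In degree $0$, this holds because $|\nu_t|$ and $|\zeta|$ are close to $1$ on the boundary. In higher degrees, it follows by writing the quadratic form in terms of the positive radial part of $\nu_e$, which is $\asymp|y|^{1-k}$. The profile $(0,t_*)+\tau_*\C$ solves the rescaled Euler--Lagrange equation of $\E$ up to a negligible error. So by the contraction principle, a negligible perturbation of it is an exact invariant solution over $|y|\le L\tau_*$. After moving $O_*$ by a negligible multiple of $\tau_*$, we have $\Phi_{O_*}=0$.

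Insert this neck, and interpolate with $u_\pm$ inside $L/2<|y|/\tau_*<L$. The result is a state $(X\cup O_*,\Om^1)$ with a forcing supported in this annulus. By \eqref{E:area},
\[
\E(\Om^1)-\E(\Om)=\rho\tau_*^k\big(\kappa+O(L^{2-k})\big).
\]
For small $d$, the constants here and in the bound for the forcing do not depend on $T$. Apply Lemma \ref{L:path}. Since $\tau_*\ge(1+\ep_1/2)\theta(O_*)$, we obtain
\[
\E(\Om^0)-\E(\Om)\ge\lambda(1+\delta_1\ep/2)^k(1-CT^{2-k}\ep).
\]
This exceeds $\lambda$ if $T$ is large.
\end{proof}

\section{Existence of $G$-invariant CMC doublings}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For small $d$, the set of unforced states is compact, and it is nonempty by Lemma \ref{L:start}. Let $(X,\Om)$ maximize
\[
\E(\Om)-\lambda N(X)
\]
on this set. We show that the penalty and all the constraints are inactive.

{\bf Step 1: $D\lesssim\ep$.}
Suppose $D=D_O>0$. Define $L$ by $L^{3/2-k}=\eta^{1/2}(D+\ep)$. Then $\La^{1/(2k-3)}\lesssim L\le\La$, and Proposition \ref{P:apriori}(iv) allows us to apply Proposition \ref{P:remove}. By maximality, removing $O$ lowers $\E$ by at least $\lambda$. Hence $1\le(1-D)^k(1+CL^{2-k})$, and so
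\[
D\lesssim L^{2-k}=(D+\ep)\Big(\frac{\ep}{D+\ep}\Big)^{1/(2k-3)}.
\]
This forces $D\lesssim\ep$. Consequently $\|f_O\|\lesssim\eta^{1/2}\ep$ and $\tau_O=(1+o(1))\theta(O)$ for every $O\subset X$.

{\bf Step 2: the penalty vanishes.}
By maximality and Proposition \ref{P:add}, $\Theta<1+\ep_1$. So $\E=\Ac$ near $\Om$.

{\bf Step 3: all sets near $X$ are admissible.}
On $X$ we have $\tw\asymp\theta$. So Proposition \ref{P:apriori}(i) places $X$ in the interior of $\Si_d$. It remains to show that no other plaque of $X$ lies within distance $21\La\tau_O$ of a plaque of $O\subset X$.

Suppose this fails along a sequence $d\to0$. Apply Proposition \ref{P:remove} with $L=\La$. Since $\gamma/\kappa=k/2$, maximality gives $1\le(1-D_O)^k(1+kI_O/2+o(\ep))$, and hence
\begin{equation}\label{E:keep}
D_O\le\tfrac12I_O+o(\ep).
\end{equation}
In the variable $\xi=y/(\La\tau_O)$, consider
\[
W=\frac{(1+\ep_1)\theta(O)-w}{\ep\tau_O}.
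\]
By Step 2, $W\ge-o(1)$ on compact sets. By Step 1, for fixed $0<|\xi|\le1$,
\[
W=\gamma\Ga(\xi)+\delta_1+(1+o(1))D_O/\ep+O(|\xi|^{1/2})+o(1).
\]
In particular $D_O/\ep$ is bounded. The same expansion holds about every other plaque of $X$. By \eqref{E:w0} and Harnack's inequality, a subsequence of $W$ converges to a function $W_\infty\ge0$. It is harmonic off a locally finite set $\{\xi_j\}$, with a pole $\gamma\Ga(\xi-\xi_j)$ at each $\xi_j$.

By the maximum principle, $W_\infty\ge\gamma\sum_j\Ga(\xi-\xi_j)$. Put $I=\gamma\sum_{\xi_j\ne0}\Ga(\xi_j)$, so that $I\ge\lim I_O/\ep$. Letting $\xi\to0$ and using \eqref{E:keep}, we find that $I$ is finite and
\[
I\le\delta_1+\lim D_O/\ep\le\delta_1+I/2.
\]
Hence $I\le2\delta_1<\gamma\Ga(21)$. This contradicts the existence of a point with $0<|\xi_j|\le21$.

{\bf Step 4: the multipliers vanish.}
Move one orbit $O\subset X$ to the nearby orbit with normal coordinate $y\in\R^k$. By Step 3 and Propositions \ref{P:apriori} and \ref{P:linear}, the state extends to a smooth family of unforced states $(X_y,\Om_y)$. Let $\alpha_O$ be the Lagrange multiplier of $\Phi_O$. Differentiating the constraints and using maximality gives
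\[
0=\partial_y\E(\Om_y)\big|_{y=0}=-\alpha_O\cdot\partial_y\Phi_{O_y}(\Om)\big|_{y=0}.
\]
The matrix $\tau_O\partial_y\Phi_{O_y}(\Om)$ is close to its value on $\C$, which is invertible. So $\alpha_O=0$.

Thus $\Om$ is critical for $\Ac$ under all invariant variations. Its mean curvature is an invariant function, so it equals $c$. This proves (i).

{\bf Step 5: the limit $d\to0$.}
By Proposition \ref{P:apriori}, $m$ and $w$ tend to zero, the slopes off the cells tend to zero, and the area over the cells is negligible. This proves (ii). Integrating \eqref{E:w} with $\pi=0$ gives
\[
(\gamma+o(1))\sum_O\rho(O)\tau_O^{k-1}=c\,\mH^n(\Si)+o(1).
\]
Each summand is $O(d^{k-1})$. So $N(X)\gtrsim d^{1-k}$, which proves (iii).
\end{proof}

By (ii), the enclosed volumes are positive and tend to zero. So infinitely many of the hypersurfaces $\partial\Om_j$ are distinct.

\begin{proof}[Proof of Corollary \ref{C:generic}]
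We use two results of Wang \cite{W1}. If all orbits have codimension between $3$ and $7$, every invariant metric admits a smooth, closed, embedded, $G$-invariant minimal hypersurface. For a generic invariant metric, no finite cover of such a hypersurface has a nontrivial Jacobi field \cite[Theorem 1.3]{W1}. Apply Theorem \ref{T:main} to the $G$-orbit of one component.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:mirror}]
The group $G'$ generated by $G$ and the reflection is compact, and it has the same cohomogeneity as $G$. It permutes the codimension one components of the fixed set of the reflection, which are closed and totally geodesic. Let $\Si$ be the $G'$-orbit of one of them. The reflection changes the sign of every normal field along $\Si$, so $\Si$ is $G'$-nondegenerate. Apply Theorem \ref{T:main} to $G'$.
\end{proof}

\end{document}
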